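\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Spec}{\mathcal{E}}

\begin{document}

\title[Intervals of Furstenberg entropy]{Intervals of Furstenberg entropy for hyperbolic groups and Kazhdan groups of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Poisson boundary of a random walk with finite entropy and finite logarithmic moment on a finitely generated acylindrically hyperbolic group is the endpoint of a path of its own factors along which the Furstenberg entropy is continuous and not constant. Hence the entropy spectrum contains an interval. This answers a question of Nevo and Zimmer for all non-elementary hyperbolic groups, including those with property (T), for mapping class groups and for $\mathrm{Out}(F_n)$. We deduce the same answer for $\mathrm{Sp}(n,1)$ and $F_{4(-20)}$.
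\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

In this paper we study the values that the Furstenberg entropy takes on ergodic stationary actions. Let $\mu$ be a probability measure on a group $G$. A $G$-space $Y$ with a probability measure $\nu$ is \emph{stationary} if $\mu*\nu=\nu$, and its \emph{Furstenberg entropy} is
$$
h_\mu(Y)=\int_G D(g\nu\,\|\,\nu)\,d\mu(g),
$$
where $D$ is the relative entropy. The largest value, denoted by $h(G,\mu)$, is attained on the Poisson boundary. The factors of the Poisson boundary are called \emph{$\mu$-boundaries}, and all of them are ergodic. The \emph{entropy spectrum} $\Spec(G,\mu)$ is the set of entropies of ergodic stationary spaces. Nevo and Zimmer \cite[p.~323]{NZ}, in their work on semisimple Lie groups, raised the problem of describing this set and, as a first step, of deciding whether it contains an interval.

The first positive answer is due to Bowen \cite{Bo}, who proved that $\Spec(G,\mu)=[0,h(G,\mu)]$ for the simple random walk on a free group. He constructed paths of invariant random subgroups along which the entropy is continuous. The result was extended to finitely supported measures by Hartman and Yadin \cite{HY}, to virtually free groups by Ron-George and Yadin \cite{RY}, and to measures on free groups with finite entropy and finite logarithmic moment by Brieussel and Zheng \cite{BZ}.\footnote{Continuity of entropy for Bowen's bundles is also the subject of the recent preprint \cite{BO}.} By inducing from a free lattice in $\mathrm{SL}(2,\mathbb R)$, Brieussel and Zheng also determined the spectrum of $\mathrm{SL}(d,\mathbb R)$.

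All these intervals come from free groups, and much less is known for groups of rank one with property (T). For them $0$ is an isolated point of the spectrum, by a theorem of Nevo \cite{Ne}. Brieussel and Zheng ask about the spectra of other simple Lie groups and single out $\mathrm{Sp}(n,1)$, $n\ge2$, and $F_{4(-20)}$. For general non-elementary hyperbolic groups the best result we know is that of Dodds \cite{Do}: the $\mu$-boundaries have infinitely many different entropies (see also \cite{TZ} for free groups). To our knowledge no interval has been found for $\mathrm{Sp}(n,1)$, for $F_{4(-20)}$, or for any hyperbolic group with property (T).

Our construction resembles the method of Gorodetski and Pesin \cite{GP}, which goes back to Sigmund \cite{Si}. To join two ergodic measures of a diffeomorphism they place them in a common horseshoe and move through Markov measures, whose entropy varies continuously. Here the analogous ``horseshoe'' lies in the space of subgroups of $G$. Take a high power of a loxodromic element and impose only some of its conjugates as relations. The possible choices form a full shift, and the resulting quotient spaces are hyperbolic with a common constant. We prove that this uniformity makes the entropy continuous, and then we move along a path of measures on the shift.

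We pass to the statements. A measure $\mu$ on a countable group is always assumed to be \emph{generating}, that is, its support generates the group as a semigroup. We write $|g|$ for the word length and use two conditions:
\begin{enumerate}
\item[(H1)] \emph{The group $G$ is finitely generated and acylindrically hyperbolic, i.e., it has a non-elementary acylindrical action on a Gromov hyperbolic space \cite{Os}.}
\item[(H2)] \emph{Both $-\sum_g\mu(g)\log\mu(g)$ and $\sum_g\mu(g)\log(1+|g|)$ are finite.}
\end{enumerate}
Groups satisfying (H1) are discussed in Section \ref{s.examples}. Condition (H2) holds for every measure with finite first moment. No symmetry of $\mu$ is required.

\begin{theorem}\label{t.main}
Assume (H1) and (H2). There are $\mu$-boundaries $B_t$, $t\in[0,1]$, such that $B_1$ is the Poisson boundary, $B_s$ is a factor of $B_t$ for $s\le t$, the function $t\mapsto h_\mu(B_t)$ is continuous, and $h_0:=h_\mu(B_0)<h(G,\mu)$. In particular, $\Spec(G,\mu)$ contains the interval $[h_0,h(G,\mu)]$.
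\end{theorem}

An \emph{invariant random subgroup} is a conjugation invariant probability measure $\lambda$ on the space of subgroups of $G$. Its entropy, as in \cite{Bo,RY}, is $\lim_n\frac1n\int H(KX_n)\,d\lambda(K)$, where $X_n$ is the random walk and $H$ is the Shannon entropy.

\begin{theorem}\label{t.irs}
Assume (H1) and (H2). Every number in $[h_0,h(G,\mu)]$ is the entropy of an ergodic invariant random subgroup of $G$.
\end{theorem}

We next turn to the original setting of Nevo and Zimmer. A measure on a Lie group is \emph{admissible} if its support generates the group as a semigroup and one of its convolution powers is absolutely continuous.

\begin{theorem}\label{t.lie}
Let $L$ be $\mathrm{Sp}(n,1)$, $F_{4(-20)}$, or any other connected noncompact semisimple Lie group with finite center. Let $\mu$ be an admissible measure with $h(L,\mu)<\infty$. Then $\Spec(L,\mu)$ contains a nondegenerate interval with right endpoint $h(L,\mu)$.
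\end{theorem}

These theorems do not determine the whole spectrum, and they give no estimate for the length of the interval. For hyperbolic groups the rest of the spectrum can be complicated.

\begin{theorem}\label{t.gaps}
For every $k\ge1$ there are a hyperbolic group $G$ and a symmetric finitely supported measure $\mu$ such that at least $k$ connected components of $\Spec(G,\mu)$ are nondegenerate intervals.
\end{theorem}

\begin{remark}
Several ingredients are borrowed. The geometric input is the theory of rotating families of Dahmani, Guirardel and Osin \cite{DGO}. Their free normal subgroups were used to produce invariant random subgroups in \cite{BGK}, and the group $G/M$ below is a wreath-like product in the sense of \cite{CIOS}. Opening loops at random is Bowen's idea \cite{Bo}. Subgroups that depend on a point of a stationary space, and induction through a parabolic subgroup, appear in \cite{BZ}. Lemma \ref{l.product} is an entropy version of the cancellation argument behind Haagerup's inequality \cite{Ha}. It takes the place of the identification of boundaries by Kaimanovich's criteria \cite{K00}, on which the proof of continuity in \cite{BZ} relies.
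\end{remark}

\section{Examples}\label{s.examples}

Here we indicate the range of the theorems and the role of the hypotheses.

\subsection{Groups satisfying Condition (H1)}
We refer to \cite{DGO,Os} for the acylindrical hyperbolicity of the groups below.

\vspace{5pt}
{\bf Example 1.} Every non-elementary hyperbolic group satisfies (H1). This includes cocompact lattices in $\mathrm{Sp}(n,1)$, $n\ge2$, and in $F_{4(-20)}$. They have property (T), so none of their finite index subgroups maps onto a nontrivial free group. For the simple random walk on such a group, the spectrum has a gap at its lower end by \cite{Ne} and an interval at its upper end by Theorem \ref{t.main}.

\vspace{5pt}
{\bf Example 2.} Condition (H1) holds for non-uniform lattices in simple Lie groups of rank one with finite center, for mapping class groups of closed surfaces of genus at least two, and for $\mathrm{Out}(F_n)$, $n\ge2$. A stationary space of a quotient group is a stationary space of the group itself. Thus under (H2) the spectrum contains an interval for every finitely generated group with an acylindrically hyperbolic quotient.

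\subsection{Groups that do not satisfy Condition (H1)}
Let $G$ be a torsion-free cocompact lattice in $\mathrm{SL}(3,\mathbb R)$, with a measure of finite first moment whose Poisson boundary is the flag manifold with its smooth measure class \cite{F71,LS,K92}. By the factor theorem of Margulis \cite{Ma} there are only four $\mu$-boundaries. By \cite{SZ} an ergodic invariant random subgroup has entropy $0$ or $h(G,\mu)$. So Theorems \ref{t.main} and \ref{t.irs} fail without (H1). There are also solvable groups whose Poisson boundary has no intermediate factors \cite{BHO}.

We do not know whether $\Spec(G,\mu)$ contains an interval whenever $0<h(G,\mu)<\infty$, nor whether the logarithmic moment can be dropped from (H2).

\section{Proofs}\label{s.proofs}

We write $H(\cdot\,|\,\cdot)$ for conditional entropy and $I(\cdot\,;\cdot)$ for mutual information. The random walk is $X_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$. The image of $\mu$ in a quotient group is again denoted by $\mu$. We use the following standard facts, see \cite{KV,NZ,BS,Z78}. The first two hold also for admissible measures on Lie groups.
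\begin{enumerate}
\item[(F1)] One has $h_{\mu^{*n}}(Y)=nh_\mu(Y)$. Passing to a factor does not increase entropy. If the entropy is finite, it is preserved exactly when all derivatives $dg\nu/d\nu$ are measurable with respect to the factor.
\item[(F2)] On the Poisson boundary these derivatives span a dense subspace of $L^1$. In particular, if $h(G,\mu)<\infty$, every proper factor has smaller entropy.
\item[(F3)] If $H(X_1)<\infty$, then $H(X_{n+1})-H(X_n)$ decreases to $h(G,\mu)$.
\item[(F4)] A normal subgroup that acts trivially on the Poisson boundary is amenable. A nontrivial Poisson boundary has no atoms.
\end{enumerate}
The Gromov product is $(x|y)_o=\frac12(d(o,x)+d(o,y)-d(x,y))$. A space is $\delta$-hyperbolic if $(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta$ for all $x,y,z,o$.

\begin{proof}[Proof of Theorem \ref{t.main}]
We begin by constructing the shift in the space of subgroups.

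\begin{lemma}\label{l.shift}
Assume (H1). There are normal subgroups $M\subset N$ of $G$, a countably infinite $G$-set $T$, normal subgroups $K_A$ of $M$ indexed by the subsets $A\subset T$, and a constant $\ell$ with the following properties.
\begin{enumerate}
\item The groups $M$ and $G/N$ are non-amenable. The group $N$ acts trivially on $T$, and $G/N$ acts transitively with finite stabilizers.
\item The group $K_A$ increases with $A$, $K_\emptyset=\{e\}$, $K_T=M$, and $gK_Ag^{-1}=K_{gA}$ for $g\in G$. For each $g$, whether $g\in K_A$ depends only on the intersection of $A$ with some finite set.
\item The group $M/K_A$ acts by isometries on a $1$-hyperbolic length space with a base point $o$. Every nontrivial element moves every point by at least $25$, and $d(o,go)\le\ell|g|$ for $g\in M$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l.shift}]
Let a group act by isometries on a geodesic $\delta$-hyperbolic space $X$, $\delta>0$. A \emph{rotating family} is an invariant set $C\subset X$ together with subgroups $G_c$ fixing $c$, for $c\in C$, such that $G_{gc}=gG_cg^{-1}$. It is \emph{$\rho$-separated} if distinct points of $C$ are at distance at least $\rho$. It is \emph{very rotating} if, whenever $g\in G_c\setminus\{e\}$, $d(x,c),d(y,c)\in[20\delta,40\delta]$ and $d(gx,y)\le15\delta$, every geodesic from $x$ to $y$ contains $c$. We need three results from \cite{DGO}. The first is obtained by taking a suitable power of a loxodromic element (Corollary 6.6 and Theorems 6.8 and 6.35 there).
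\begin{enumerate}
\item[(R1)] For every $\alpha>0$, an acylindrically hyperbolic group has an action as above with an $\alpha\delta$-separated very rotating family whose groups $G_c$ are the conjugates of an infinite cyclic subgroup of finite index in its normalizer.
\end{enumerate}
The other two are Theorem 5.3 and the theorem on hyperbolicity of the quotient in Chapter 5 of \cite{DGO}. There are universal constants $\alpha_0\ge200$ and $\kappa$ such that, for every $\alpha_0\delta$-separated very rotating family, the group $R$ generated by all $G_c$ has the following properties.
\begin{enumerate}
\item[(R2)] It is the free product of the groups $G_c$, $c\in S$, for some $S\subset C$. Each element of $R$ either lies in some $G_c$, $c\in C$, or is loxodromic and preserves a geodesic line containing a point of $C$.
\item[(R3)] The quotient $R\backslash X$ is $\kappa\delta$-hyperbolic.
\end{enumerate}
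Apply (R1) with $\alpha\ge\max\{\alpha_0,25\kappa\}$ and rescale the metric so that $\kappa\delta=1$. Then $C$ is $25$-separated. Every $R$-invariant subset of $C$ defines a very rotating family for the group $R$, to which (R2) and (R3) apply as well.

A nontrivial $g\in G_c$ fixes no other point $c'\in C$. Indeed, otherwise the point $x\in[c,c']$ at distance $30\delta$ from $c$ would satisfy $d(gx,x)\le15\delta$, and the very rotating condition would fail for $y=x$. Hence $G_c$ determines $c$, and $G$ is transitive on $C$.

Next, $S$ meets every $R$-orbit in $C$ exactly once. It does so at most once because distinct free factors are not conjugate. The subfamily indexed by $RS$ still generates $R$. By (R2) for this subfamily, a nontrivial element of any $G_c$ lies in some $G_{c'}$ with $c'\in RS$, and then $c=c'$. Also $|S|\ge2$, since otherwise $G_c$ would be normal and $G$ virtually cyclic.

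Now replace each $G_c$ by its subgroup of index three. The family remains very rotating, so the above remarks apply to it. Let $N$ be the group generated by the new family. Then $R/N$ is a free product of at least two copies of $\mathbb Z/3\mathbb Z$, and so $G/N$ is non-amenable. From now on $G_c$ denotes the smaller group.

Let $T$ be the set of $N$-orbits in $C$. The stabilizer of $c$ in $G$ contains $G_c$ with finite index, so $G/N$ acts on $T$ transitively with finite stabilizers. In particular, $T$ is infinite. The group $N$ is free on elements $x_\tau$, $\tau\in T$, and the groups $G_c$ with $c\in\tau$ are the $N$-conjugates of $\langle x_\tau\rangle$. Put
$$
M=[N,N],\qquad N_A=\langle G_c: c\in\tau,\ \tau\in A\rangle,\qquad K_A=M\cap N_A .
$$
The group $M$ is free and non-abelian, which completes (1). The group $N_A$ is the kernel of the endomorphism of $N$ that deletes the letters $x_\tau$, $\tau\in A$. Since a word involves finitely many letters, (2) follows.

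For (3) take the length space $N_A\backslash X$, which is $1$-hyperbolic by (R3). Since $N_A$ is normal in $N$, the group $M/K_A$ acts on it. As a base point take the image of a fixed $o\in X$, and let $\ell$ be the largest displacement of $o$ by a generator of $G$.

Let $g\in M\setminus K_A$ and $k\in N_A$. We must show that $kg$ moves every point of $X$ by at least $25$. Suppose that $kg\in G_c$ with $c\in\tau$. If $\tau\in A$, then $g\in N_A$, which is excluded. If $\tau\notin A$, then the exponent sum of $x_\tau$ vanishes on $M$ and on $N_A$ and is injective on $G_c$. So $kg=e$, and again $g\in N_A$. Thus by (R2) the element $kg$ translates a geodesic line through some $c\in C$, and for every $x\in X$
$$
d(x,kgx)\ge\lim_{j\to\infty}\frac1j\,d(x,(kg)^jx)=d(c,kgc)\ge25. \qedhere
$$
\end{proof}

The next lemma says that in such groups a product of two independent elements almost determines its factors. It is essential that the bound depends neither on the group nor on the second factor.

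\begin{lemma}\label{l.product}
Let a countable group $F$ act by isometries on a $1$-hyperbolic length space with a base point $o$, so that every nontrivial element moves every point by at least $25$. If $a$ and $b$ are independent random elements of $F$, then
$$
H(a\,|\,ab)\le 7+4\,\E\log\big(1+d(o,ao)\big).
$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l.product}]
Write $\|f\|=d(o,fo)$, and take all Gromov products at $o$. For $f\in F$ and an integer $0\le j\le\|f\|$ fix a point $p(f,j)$ at arc length $j$ on a path from $o$ to $fo$ of length at most $\|f\|+1$. Since $(z|w)\ge d(o,w)-d(z,w)$ for all $z,w$, we have
\begin{equation}\label{e.point}
d(o,p(f,j))\le j,\qquad (p(f,j)\,|\,fo)\ge j-1.
\end{equation}
Let $r$ and $s$ be the integer parts of $(a^{-1}o|bo)$ and $(ao|abo)$. These two products add up to $\|a\|$, so $r+s\le\|a\|<r+s+2$.

Take independent copies $b_1,b_2,\dots$ of $b$, independent of $(a,b)$. Let $J$ be the first index $i$ with $(a^{-1}o|b_io)\ge r$. If $J>k$, then $b$ gives a strictly larger Gromov product with $a^{-1}o$ than each of $b_1,\dots,b_k$. By exchangeability, $\Prob(J>k)\le1/(k+1)$.

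Put $x=p(b_J,r)$ and $y=p(ab,s)$. We claim that
\begin{equation}\label{e.close}
d(ax,y)\le12.
\end{equation}
By \eqref{e.point} and hyperbolicity, $(x|a^{-1}o)\ge r-2$. Hence
$$
d(o,ax)=d(a^{-1}o,x)\le\|a\|+r-2(r-2)\le s+6 .
$$
Also $(ax|ao)\ge\|a\|-d(x,o)\ge s$ and, again by \eqref{e.point} and hyperbolicity, $(y|ao)\ge s-2$. So $(ax|y)\ge s-3$ and $d(ax,y)\le(s+6)+s-2(s-3)=12$.

For given $x$ and $y$ at most one element of $F$ satisfies \eqref{e.close}. Thus $a$ is a function of $ab$, the sequence $(b_i)$ and the integers $J,r,s$. As the sequence is independent of $(a,b)$,
$$
H(a\,|\,ab)=H\big(a\,|\,ab,(b_i)\big)\le H(J)+H(r)+H(s).
$$
Comparison with the distribution $6\pi^{-2}(1+k)^{-2}$ shows that a nonnegative integer random variable $\xi$ has $H(\xi)\le1+2\,\E\log(1+\xi)$. It remains to note that $r,s\le\|a\|$ and
$$
\E\log(1+J)=\sum_{k\ge0}\Prob(J>k)\log\frac{k+2}{k+1}\le\sum_{k\ge0}\frac1{(k+1)^2}<2. \qedhere
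$$
\end{proof}

We combine the two lemmas into an estimate that is uniform over the shift. Denote by $\hat X_n$ the image of $X_n$ in $G/M$.

\begin{lemma}\label{l.uniform}
Assume (H1) and (H2). There is a sequence $\varepsilon_n\to0$ with the following property. Let $n<m$, and let $\theta$ be a random variable with values in a standard Borel space such that $X_n$ and $X_n^{-1}X_m$ are conditionally independent given $(\theta,\hat X_n,\hat X_m)$. Then for every set $A=A(\theta)\subset T$ depending measurably on $\theta$,
$$
H(K_AX_n\,|\,\theta,K_AX_m)\le n\varepsilon_n .
$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l.uniform}]
Put $\Xi=(\theta,\hat X_n,\hat X_m)$. The coset $K_AX_m$ determines $\hat X_m$, so the entropy in question is at most
\begin{equation}\label{e.two}
H(\hat X_n\,|\,\hat X_m)+H(K_AX_n\,|\,\Xi,K_AX_m).
\end{equation}
By (F3) for $G/M$, the first term is
$$
H(\hat X_n)+H(\hat X_{m-n})-H(\hat X_m)\le H(\hat X_n)-nh(G/M,\mu)=o(n).
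$$
For the second term let $\sigma:G/M\to G$ select a shortest element in each coset, and put
$$
a=X_n\,\sigma(\hat X_n)^{-1},\qquad b=\sigma(\hat X_n)\,(X_n^{-1}X_m)\,\sigma(\hat X_m)^{-1}.
$$
Then $a,b\in M$, $|a|\le2|X_n|$ and $ab=X_m\sigma(\hat X_m)^{-1}$. Given $\Xi$, the set $A$ is fixed and $a,b$ are independent. Moreover, knowing $K_AX_n$ (respectively, $K_AX_m$) is then the same as knowing the image of $a$ (respectively, $ab$) in $M/K_A$. By Lemma \ref{l.shift}(3) and Lemma \ref{l.product}, the second term in \eqref{e.two} is at most $7+4\,\E\log(1+2\ell|X_n|)$. This is $o(n)$, because
$$
\log(1+|X_n|)\le\log n+\max_{i\le n}\log(1+|g_i|)
$$
and the expected maximum of $n$ identically distributed integrable variables is $o(n)$. Neither bound depends on $m$, $\theta$ or $A$.
\end{proof}

We can now construct the path. Replacing $\mu$ by $\frac12(\delta_e+\mu)$ keeps the boundaries and halves all entropies, so we may assume that $\mu(e)\ge\frac12$. Consider the space of trajectories with a fully supported initial distribution, on which $G$ acts by left multiplication. Since the walk is lazy, its tail $\sigma$-algebra coincides modulo null sets with the shift invariant one, that is, with the $\sigma$-algebra of the Poisson boundary $(B,\nu)$.

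Let $\bar B$ be the Poisson boundary of $G/N$, and let $\theta\in\bar B$ be the boundary point of the projected trajectory. By (F4) the space $\bar B$ has no atoms. Fix a Borel injection $f:\bar B\to(0,1)$ and a point $\tau_0\in T$, and define
$$
\omega_\tau(\theta)=\min\{f(g^{-1}\theta): g\in G/N,\ g\tau_0=\tau\}.
$$
The minimum is over a finite set, so the law of $\omega_\tau$ has no atoms. Also $\omega_{g\tau}(g\theta)=\omega_\tau(\theta)$. For $t\in[0,1]$ put
$$
K^t(\theta)=K_{\{\tau\,:\,\omega_\tau(\theta)>t\}},\qquad Y^t_n=\big(\theta,K^t(\theta)X_n\big).
$$
Then $K^t(g\theta)=gK^t(\theta)g^{-1}$, so $Y_n^t$ is an equivariant function of the trajectory. Hence the tail $\sigma$-algebra $\mathcal B_t$ of the process $(Y_n^t)_n$ is a $G$-invariant subalgebra of the tail of the walk, and it defines a $\mu$-boundary $B_t$.

The groups $K^t(\theta)$ decrease from $K^0=M$ to $K^1=\{e\}$. Therefore $\mathcal B_t$ increases with $t$, $B_1=B$, and $B_0$ is the Poisson boundary of $G/M$. The non-amenable group $M$ acts trivially on $B_0$. By (F4) and (F2),
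$$
h_0=h(G/M,\mu)<h(G,\mu).
$$

It remains to prove continuity. From here on the walk starts at $e$. Write $\theta=X_m\theta_m$, where $\theta_m$ is a function of the increments $\zeta_m=(g_{m+1},g_{m+2},\dots)$. For $n<m$ the variables $X_n$, $X_n^{-1}X_m$ and $\theta_m$ are independent. Conditioning on $(\theta,\hat X_n,\hat X_m)$ amounts to conditioning on $\theta_m$ and on the images of the first two variables in $G/M$. So Lemma \ref{l.uniform} applies and gives
\begin{equation}\label{e.unif}
H(Y_n^t\,|\,Y_m^t)\le n\varepsilon_n .
\end{equation}

Given $\theta_m$, the past $(X_1,\dots,X_m)$ is independent of $\zeta_m$, and $Y^t_m$ is a function of the past. Since $Y_m^t$ determines $\theta_m$, the past and $\zeta_m$ are independent given $Y^t_m$. The sequence $(Y^t_k)_{k\ge m}$ is a function of $Y^t_m$ and $\zeta_m$. It follows that for $m\ge n$
$$
I(X_n;Y_m^t)=I\big(X_n;(Y_k^t)_{k\ge m}\big).
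$$
As $H(X_n)<\infty$, this quantity decreases to $I(X_n;\mathcal B_t)$ when $m\to\infty$. The law of the point of $B$ given $X_n=g$ is $g\nu$, so the limit is $h_{\mu^{*n}}(B_t)=nh_\mu(B_t)$. On the other hand,
$$
I(X_n;Y_n^t)\le I(X_n;Y_m^t)+H(Y_n^t\,|\,Y_m^t).
$$
Together with \eqref{e.unif} this gives, for all $n$ and $t$,
\begin{equation}\label{e.approx}
0\le\frac1n\,I(X_n;Y_n^t)-h_\mu(B_t)\le\varepsilon_n .
\end{equation}

Finally, fix $n$ and let $q_\theta$ be the conditional law of $X_n$ given $\theta$. Then
$$
I(X_n;Y_n^t)=H(X_n)-\E\log\frac{q_\theta(K^t(\theta)X_n)}{q_\theta(X_n)} .
$$
Fix $t$. Almost surely no $\omega_\tau(\theta)$ equals $t$. In that case Lemma \ref{l.shift}(2) shows that the indicator of $K^{s}(\theta)$ converges pointwise on $G$ to that of $K^t(\theta)$ as $s\to t$. So the expression under the expectation converges almost surely. It lies between $0$ and the integrable function $-\log q_\theta(X_n)$. Thus $I(X_n;Y_n^t)$ is continuous in $t$, and by \eqref{e.approx} the function $h_\mu(B_t)$ is a uniform limit of continuous functions.
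\end{proof}

\begin{proof}[Proof of Theorem \ref{t.irs}]
Let $A$ contain each point of $T$ with probability $1-t$, independently of the other points and of the walk. Since $G$ is transitive on the infinite set $T$, this Bernoulli measure is ergodic, and $K_A$ is an ergodic invariant random subgroup. Put $H_n(t)=H(K_AX_n\,|\,A)$. By Lemma \ref{l.shift}(2) and dominated convergence, $H(K_AX_n)$ is a continuous function of $A\in\{0,1\}^T$. So $H_n(t)$ is continuous in $t$.

The set $X_n^{-1}A$ has the same law as $A$, whence $H(K_AX_m\,|\,A,K_AX_n)=H_{m-n}(t)$. By the chain rule and Lemma \ref{l.uniform} with $\theta=A$,
$$
0\le H_n(t)+H_{m-n}(t)-H_m(t)=H(K_AX_n\,|\,A,K_AX_m)\le n\varepsilon_n .
$$
Summing over $m=2n,3n,\dots$ we see that $H_n(t)/n$ differs from the entropy of $K_A$ by at most $\varepsilon_n$. So this entropy is continuous in $t$. It equals $h(G/M,\mu)=h_0$ at $t=0$ and $h(G,\mu)$ at $t=1$.
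\end{proof}

\begin{proof}[Proof of Theorem \ref{t.lie}]
We first restate the continuity in Theorem \ref{t.main} in a form that does not mention the random walk.

\begin{lemma}\label{l.filtration}
In the setting of Theorem \ref{t.main}, for every $\varphi\in L^1(B,\nu)$ the map $t\mapsto\E(\varphi\,|\,\mathcal B_t)$ is continuous in $L^1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l.filtration}]
Put $\rho_g^t=\E(dg\nu/d\nu\,|\,\mathcal B_t)$. For $s<t$, (F1) and Pinsker's inequality give
$$
n\big(h_\mu(B_t)-h_\mu(B_s)\big)=\sum_g\mu^{*n}(g)D(\rho_g^t\nu\,\|\,\rho_g^s\nu)\ge\frac12\sum_g\mu^{*n}(g)\|\rho_g^t-\rho_g^s\|_1^2 .
$$
Every $g$ is charged by some $\mu^{*n}$, so the claim holds for $\varphi=dg\nu/d\nu$. It extends to all $\varphi$ by (F2).
\end{proof}

Let $P$ be a minimal parabolic subgroup of $L$. The Poisson boundary of $(L,\mu)$ is $L/P$ with a measure $\nu_P$ in the smooth class \cite{F63}. Let $Q\supset P$ be the parabolic subgroup attached to one simple restricted root; in rank one $Q=L$. Then $S=Q/P$ is the sphere at infinity of a symmetric space of rank one, and $Q$ acts on it through an open subgroup $\bar Q$ of the isometry group.

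Choose a torsion-free cocompact lattice $\Lambda$ in the identity component $\bar Q^\circ$, and let $R$ be its preimage in $Q$. The space $Q/R=\bar Q/\Lambda$ has a $Q$-invariant probability measure $m$. The group $P$ acts ergodically on it. Indeed, its image meets every component of $\bar Q$, because $\bar Q^\circ$ is transitive on $S$, and Moore's theorem \cite{Z84} applies on each component of $\bar Q/\Lambda$.

Consider the $L$-space
$$
Y=\{(xR,yP)\in L/R\times L/P: xQ=yQ\}.
$$
It fibers over $L/P$, and the fiber over $yP$ carries the measure $ym$. These measures are permuted by $L$. Their integral $\eta$ against $\nu_P$ is therefore stationary, and $\rho_g:=dg\eta/d\eta$ is the pullback of $dg\nu_P/d\nu_P$. In particular, $h_\mu(Y)=h(L,\mu)$. The space $(Y,\eta)$ is ergodic, being induced from an ergodic action of $P$.

The space $Y$ also fibers over $L/R$ with fiber $S$. A Borel section of $L\to L/R$ identifies $Y$ with $L/R\times S$, and the action becomes
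$$
g(z,\xi)=(gz,c(g,z)\xi)
$$
for a Borel cocycle $c$ with values in $\Lambda$. The measure $\eta$ is equivalent to $\lambda\otimes\nu$, where $\lambda$ is a smooth positive probability measure on $L/R$ and $\nu$ is a visual measure on $S$.

By the discretization of Brownian motion \cite{F71,LS,K92,BL}, $(S,\nu)$ is the Poisson boundary of a fully supported measure on $\Lambda$ with finite first moment. The group $\Lambda$ is non-elementary hyperbolic, so Theorem \ref{t.main} provides $\Lambda$-factors $B_t$ of $S$ with $B_0\neq B_1=S$. The cocycle $c$ makes $Y_t=L/R\times B_t$ an $L$-factor of $Y$, and so an ergodic stationary space. Denote its $\sigma$-algebra by $\mathcal F_t$.

We check that $h_\mu(Y_t)$ is continuous. Let $E_t$ be the conditional expectation on $\mathcal F_t$ with respect to $\lambda\otimes\nu$. By Lemma \ref{l.filtration}, $t\mapsto E_t\varphi$ is continuous in $L^1$ when $\varphi$ is a product of a function of $z$ and a function of $\xi$, and hence for all integrable $\varphi$. If $p_g$ is the density of $g\eta$ with respect to $\lambda\otimes\nu$, then the Radon--Nikodym derivative of $g$ on $Y_t$ is
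$$
\rho_g^t=\frac{E_tp_g}{E_tp_e}=\E_\eta(\rho_g\,|\,\mathcal F_t).
$$
So $t\mapsto\rho_g^t$ is continuous in measure. With $\Phi(u)=u\log u-u+1$ we have, by Jensen's inequality,
$$
h_\mu(Y_t)=\iint\Phi(\rho_g^t)\,d\eta\,d\mu(g),\qquad 0\le\Phi(\rho_g^t)\le\E_\eta\big(\Phi(\rho_g)\,|\,\mathcal F_t\big).
$$
Since $h_\mu(Y)<\infty$, for $\mu$-almost every $g$ the functions $\Phi(\rho_g^t)$ are uniformly integrable. The inner integral is then continuous in $t$ and bounded by $\int\Phi(\rho_g)\,d\eta$. Dominated convergence gives the continuity of $h_\mu(Y_t)$.

Suppose that $h_\mu(Y_0)=h_\mu(Y)$. By (F1) all $\rho_g$ are $\mathcal F_0$-measurable, and by (F2) so is the projection $Y\to L/P$. The projection to $L/R$ is $\mathcal F_0$-measurable as well, and the two projections separate the points of $Y$. This contradicts $B_0\ne S$. Hence $h_\mu(Y_0)<h_\mu(Y_1)=h(L,\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.gaps}]
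The case $k=1$ follows from Theorem \ref{t.main}. Suppose that $(\Gamma,\mu_\Gamma)$ works for $k$. Ollivier and Wise \cite{OW} proved that every finitely presented group is the quotient of a hyperbolic group by an infinite normal subgroup with property (T). Write $\Gamma=G/\Delta$ in this way. The group $\Delta$ is non-amenable, so $G$ is non-elementary.

Let $\mu_\Delta$ be uniform on a finite symmetric generating set $\Sigma$ of $\Delta$, and let $\mu'$ be a symmetric finitely supported lift of $\mu_\Gamma$ to $G$. For $0<\varepsilon\le\frac12$ put $\mu=(1-\varepsilon)\mu_\Delta+\varepsilon\mu'$. The $\mu$-stationary spaces on which $\Delta$ acts trivially are the $\mu_\Gamma$-stationary spaces, with entropy multiplied by $\varepsilon$.

We use a relative form of Nevo's argument \cite{Ne}. Let $(Y,\nu)$ be an ergodic $\mu$-stationary space. Let $(W,\nu_W)$ be its space of $\Delta$-ergodic components, and write $\nu=\int\nu_w\,d\nu_W(w)$. For $g\in\Sigma$,
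$$
\Big\|\sqrt{dg\nu/d\nu}-1\Big\|_2^2\le D(g\nu\,\|\,\nu)\le2|\Sigma|\,h_\mu(Y).
$$
By property (T) there is $c>0$, independent of $\varepsilon$ and $Y$, such that if $h_\mu(Y)<c$, then the Koopman representation of $\Delta$ on $L^2(Y,\nu)$ has a nonzero invariant vector.

Assume that $h_\mu(Y)<c$. Then for a set of $w$ of positive measure, $\nu_w$ is equivalent to a $\Delta$-invariant probability measure $m_w$, which is unique by ergodicity. As $\Delta$ is normal, this set is $G$-invariant, hence of full measure, and $gm_w=m_{gw}$. So $\int m_w\,d\nu_W(w)$ is stationary and equivalent to $\nu$. An ergodic stationary measure is the only stationary probability measure in its class \cite{BS}, so the two measures coincide. It follows that $h_\mu(Y)=h_\mu(W)$.

Choose $\varepsilon$ with $\varepsilon h(\Gamma,\mu_\Gamma)<c$. We have shown that
$$
\Spec(G,\mu)\cap[0,c)=\varepsilon\,\Spec(\Gamma,\mu_\Gamma).
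$$
Thus the spectrum has at least $k$ nondegenerate components to the left of the gap $(\varepsilon h(\Gamma,\mu_\Gamma),c)$. When $Y$ is the Poisson boundary, (F4) and (F2) give $h_\mu(W)<h_\mu(Y)$, and so $h(G,\mu)\ge c$. Theorem \ref{t.main} now provides one more nondegenerate component, to the right of the gap.
\end{proof}

\end{document}
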